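# There are no red dwarf Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blokh and Oversteegen proved that the Julia set of a basic uniCremer polynomial is either *solar* or a *red dwarf*. We show that the second case never occurs, in any degree. Moreover, for every periodic angle, and for every angle outside a set of packing dimension zero, the impression is a single point that lies in no other impression. No assumption is made on the rotation number or on the critical orbits.

## 1. Introduction

Let $P$ be a polynomial of degree $d\ge2$ with connected Julia set $J$. Write $\mathbb T=\mathbb R/\mathbb Z$ and $\sigma(t)=dt$. Let $R_t$ be the external ray of angle $t$ and $\operatorname{Imp}(t)$ its impression.

The polynomial is *basic uniCremer* if it has a Cremer periodic point $p$ and no repelling or parabolic periodic point is the landing point of two rays. Call an angle *regular* if its impression is a single point lying in no other impression. In [BO] these are the K-separate angles with degenerate impressions.

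### Previous results

The main theorem of Blokh and Oversteegen [BO, Theorem 5.10], which extends their quadratic result [BO06], is a dichotomy. A basic uniCremer Julia set is of one of two types.

* **Solar.** All angles with dense orbit, and a dense set of periodic angles, are regular. The set $J$ is connected im kleinen at the landing point of every regular ray.
* **Red dwarf.** Every impression contains $p$, no impression is a point, and $J$ is nowhere connected im kleinen.

Blokh, Buff, Chéritat and Oversteegen [BBCO] constructed solar quadratic examples and asked whether red dwarfs exist.

Dudko and Lyubich [DL] later proved that every quadratic polynomial with an irrationally indifferent fixed point has a *Mother Hedgehog*. This is an invariant full continuum, containing the fixed point and a critical point, on which the map is injective. It confines the only critical orbit, and I regard the quadratic case of part (1) below as implicit in their work.

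Dudko, Luo and Zhang [DLZ] constructed Mother Hedgehogs for limits of polynomials having *all* critical points on the boundary of a bounded type Siegel disk. For general polynomials their existence is left as a conjecture [DLZ, Conjecture II]. Even that conjecture would not control the remaining critical orbits.

### New results

**Theorem A.** *Let $P$ be a basic uniCremer polynomial of any degree, with Cremer point $p$ of multiplier $e^{2\pi i\alpha}$.*

1. *$J$ is solar. Thus the four equivalent conditions of [BO, Theorem 5.10] always hold.*
2. *Every periodic angle is regular.*
3. *The non-regular angles form a set of packing dimension zero, hence of Hausdorff dimension zero. For each $\delta>0$, the set $E_\delta=\{t:\operatorname{diam}\operatorname{Imp}(t)\ge\delta\}$ has upper box dimension zero.*
4. *There is a continuous monotone degree one map $\pi:\mathbb T\to\mathbb T$ such that $\pi(\sigma t)=\pi(t)+\alpha$ whenever $p\in\operatorname{Imp}(t)$.*

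By (4), uncountably many impressions contain $p$. So "dimension zero" in (3) cannot be improved to "countable".

**Corollary.** *The Julia set of a polynomial with a Cremer cycle is never an indecomposable continuum.*

*Proof.* If $J$ is indecomposable, then all impressions equal $J$ [CMR, Theorem 1.1]. Hence no two rays land together, so the polynomial is basic uniCremer and $J$ is a red dwarf. This contradicts Theorem A. ∎

The first step of the proof is a weak form of the Mother Hedgehog conjecture that holds for all polynomials.

**Theorem B.** *Let $p$ be an irrationally indifferent fixed point of a polynomial $P$ of degree at least two. There is a continuum $H$, containing $p$ and a critical point, such that $P(H)=H$ and $H\cap P^{-1}(p)=\{p\}$.*

Injectivity of $P|_H$ is neither claimed nor used.

Several ideas come from elsewhere. Buff, Chéritat and Roesch [BCR] reduced an extremal problem for the conformal radius to polynomials with all critical points on the Siegel boundary; Section 3 does this for a different functional. Limits of Siegel disks and their external circle maps come from Pérez-Marco [PM]. Lemma 5.1 is a version of the classical area argument (see [Ly]), and Proposition 5.2 adapts geometric coding trees (see [Pr]).

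## 2. Quoted results and conventions

Let $\mathcal P(\beta)$ be the set of monic polynomials $f$ of degree $d$ with $f(0)=0$ and $f'(0)=e^{2\pi i\beta}$. Write $\Delta_f$ for the Siegel disk at $0$.

**(Q1)** (Shishikura, Zhang [Zh]; see [BCR, Theorem 2 and Lemma 10].) If $\beta$ has bounded type and $f\in\mathcal P(\beta)$, then $\Delta_f$ is a Jordan domain with a critical point on its boundary. The Riemann map $\psi_f:\overline{\mathbb D}\to\overline{\Delta_f}$, with $\psi_f(0)=0$ and $\psi_f'(0)>0$, depends continuously on $f$ in the uniform norm.

Such an $f$ is called *Zakeri* if all its critical points lie on $\partial\Delta_f$. An irrational number is *eventually golden* if all but finitely many of its continued fraction entries equal $1$.

**(Q2)** ([DL, Theorem 1.3] for $d=2$; [DLZ, Theorem A] for $d\ge3$.) There is $K=K(d)$ with the following property. If $\beta$ is eventually golden and $f\in\mathcal P(\beta)$ is Zakeri, then $\overline{\Delta_f}$ lies in a closed $K$-quasidisk on which $f$ is injective.

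This deep result is all that we use from the preprints [DL] and [DLZ].

**(Q3)** Let $P$ be basic uniCremer.

* (a) The point $p$ is fixed and all other cycles in $\mathbb C$ are repelling. Hence $J$ equals the filled Julia set ([GM], [Ki]; see [BO]).
* (b) A continuum $L\subset J\setminus\{p\}$ with $P^q(L)\subset L$ for some $q\ge1$ is a point [BO, Lemma 5.4].
* (c) Let $\Sigma$ be a set of at least two angles. If $\operatorname{Imp}(\Sigma)=\bigcup_{t\in\Sigma}\operatorname{Imp}(t)$ is a continuum with pairwise disjoint forward images, then some $\sigma^n(\Sigma)$ is a single angle [BO, Theorem 4.3].

By (a), the basin of infinity is dense in $\mathbb C$. So every subcontinuum of $J$ is full, and *the intersection of two subcontinua of $J$ is connected*.

**(Q4)** If a polynomial has connected Julia set and $\mu$ is an ergodic invariant probability measure on it with positive entropy, then $\mu$-almost every point is the landing point of an external ray. Indeed, the Lyapunov exponent is positive by Ruelle's inequality. Almost every point is then accessible from the basin of infinity by Przytycki's theorem [Pr], and Lindelöf's theorem gives a landing ray.

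We also use the following standard facts.

* The set $\{(t,z):z\in\operatorname{Imp}(t)\}$ is closed, and $P(\operatorname{Imp}(t))=\operatorname{Imp}(\sigma t)$.
* Each component of the polynomial preimage of a continuum maps onto it, with a constant number of preimages counted with multiplicity.
* A closed forward $\sigma$-invariant set with zero entropy has box dimension zero.

Put $A(z)=\{t:z\in\operatorname{Imp}(t)\}$. Arguments of complex numbers are measured in turns. We normalize $p=0$ and $P\in\mathcal P(\alpha)$, with $\alpha\in(0,1)$ irrational.

## 3. Proof of Theorem B

**Lemma 3.1.** *There is $\kappa>0$ such that, for every eventually golden $\beta$ close enough to $\alpha$ and every Zakeri $f\in\mathcal P(\beta)$, we have $|f(z)|\ge\kappa|z|^2$ on $\overline{\Delta_f}$.*

*Proof.* The filled Julia set of $f$ is connected, contains $0$ and has capacity $1$. So it lies in $\overline{B(0,4)}$. Therefore the coefficients of $f$ are uniformly bounded, and its critical points are uniformly bounded away from $0$.

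Let $D$ be the quasidisk in (Q2). By quasisymmetry there is $\eta=\eta(K)>0$ such that every disk $B(x,r)$ with $x\in\partial D$ contains a disk of radius $\eta r$ disjoint from $D$.

Choose $N$ so that $\{k\beta:0\le k\le N\}$ is $\eta/50$-dense in $\mathbb T$ for all $\beta$ near $\alpha$. For $k\le N$ we have $f^k(z)=e^{2\pi ik\beta}z+O(|z|^2)$, uniformly in $f$. For small $r$, the invariant set $\overline{\Delta_f}$ meets every circle about $0$ of radius at most $2r$. Hence, for a small $r$ independent of $f$, every point of $B(0,2r)$ is at distance less than $\eta r$ from $\overline{\Delta_f}$. It follows that $\partial D$ misses $B(0,r)$, so $B(0,r)\subset D$.

By Koebe's theorems, $|f(z)|\ge|z|/4$ on $B(0,r)$ and $f(B(0,r))\supset B(0,r/4)$. Injectivity on $D$ then gives $|f|\ge r/4$ on $\overline{\Delta_f}\setminus B(0,r)$. Since $|z|\le4$ on $\overline{\Delta_f}$, the lemma follows. ∎

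**Proposition 3.2.** *Let $\beta$ have bounded type and let $\kappa>0$. If $|f(z)|\ge\kappa|z|^2$ on $\Delta_f$ for all Zakeri $f\in\mathcal P(\beta)$, then the same holds for all $f\in\mathcal P(\beta)$.*

*Proof.* For $d=2$ there is nothing to prove, so let $d\ge3$. Put $\lambda=e^{2\pi i\beta}$. Parametrize the polynomials $f_b$ by their critical points, that is, by the $(d-2)$-dimensional manifold
$$\Lambda=\Big\{b=(c_1,\dots,c_{d-1})\in\mathbb C^{d-1}: d\prod_j(-c_j)=\lambda\Big\}.$$
Fix $\rho\in(0,1)$ and put
$$u(b)=\max_{|\zeta|=\rho}\log\frac{|\psi_{f_b}(\zeta)|^2}{|\psi_{f_b}(\lambda\zeta)|},\qquad v(b)=\log(1+\|b\|^2).$$
The function $u$ is continuous, and $v$ is strictly plurisubharmonic. We must show that $u\le-\log\kappa$.

By Koebe's theorems,
$$u(b)\le C+\log\min_j|c_j|\le C-\tfrac1{d-2}\log\max_j|c_j|.$$
So for small $\varepsilon>0$ the function $u+\varepsilon v$ attains its maximum at some $b_*$. It suffices to show that $b_*$ is Zakeri: the Zakeri parameters form a bounded set, so we can then let $\varepsilon\to0$.

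Suppose instead that $S=\{j:c_j\in\partial\Delta\text{ at }b_*\}$ has at most $d-2$ elements. By (Q1) there is a closed coordinate ball $\overline B$ about $b_*$ on which no $c_j$ with $j\notin S$ lies on the Siegel boundary. Choose $\delta>0$ so that $w=\varepsilon v-\delta\|b-b_*\|^2$ is strictly plurisubharmonic on $B$. Put $F=u+w$ and $m=\max_{\partial B}F$. Then $F(b_*)>m$.

For $T\subset S$ and positive integers $(k_j)_{j\in T}$, consider
$$V=\{b\in\overline B: f_b^{k_j}(c_j)=0\text{ for all }j\in T\}.$$
We prove by downward induction on $|T|$ that $F\le m$ on every such $V$. The case $T=\emptyset$ is the desired contradiction. If $T=S$, then $V$ is empty by (Q1).

Let $T\ne S$, and suppose that $F|_V$ has a maximum greater than $m$, attained at $b_0\in B$. The set $V$ is defined by at most $d-3$ equations. So there is a nonconstant holomorphic map $b:\mathbb D\to V$ with $b(0)=b_0$ and $F\circ b>m$. Write $f_t=f_{b(t)}$, with Siegel disk $\Delta_t$ and critical points $c_j(t)$. After shrinking the disk and substituting a power of $t$, we may assume that $f_t$ has a zero $p(t)\ne0$ depending holomorphically on $t$.

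By (Q1), some $j\in S\setminus T$ satisfies $c_j(t)\in\partial\Delta_t$ for all $t$ in an uncountable set $E$. By the induction hypothesis, the functions $z_k(t)=f_t^k(c_j(t))$ never vanish. Hence the functions $z_k/p$ omit $0$ and $1$. They are bounded at each point of $E$, so by Montel's theorem $(z_k)$ is locally bounded.

For $t\in E$ we have $z_k(t)=\chi_t(\lambda^k)$, where $\chi_t$ is the Riemann map of $\Delta_t$ with $\chi_t(0)=0$ and $\chi_t(1)=c_j(t)$. By Vitali's theorem, $z_{k_i}$ converges throughout $\mathbb D$ whenever $\lambda^{k_i}$ converges. So for *every* $t$, the map $\lambda^k\mapsto z_k(t)$ extends to a continuous function $\chi_t$ on the unit circle, and $\chi_t$ depends holomorphically on $t$. Its Fourier coefficients of index $\le0$ vanish on $E$, hence identically. Thus $\chi_t$ extends holomorphically to $\mathbb D$, with
$$\chi_t(0)=0,\qquad\chi_t(1)=c_j(t),\qquad f_t(\chi_t(\zeta))=\chi_t(\lambda\zeta).$$

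The domain $\chi_t(\mathbb D)$ is bounded, invariant and contains $0$, so it lies in $\Delta_t$. The map $\psi_{f_t}^{-1}\circ\chi_t$ commutes with an irrational rotation, so it is linear. It is a rotation because $c_j(t)\notin\Delta_t$. Therefore
$$u(b(t))=\max_{|\zeta|=\rho}\log\big|\chi_t(\zeta)^2/\chi_t(\lambda\zeta)\big|$$
is subharmonic.

Now $F\circ b$ is subharmonic with an interior maximum, so it is constant. This forces $w\circ b$ to be harmonic, which contradicts the strict plurisubharmonicity of $w$. ∎

*Proof of Theorem B.* Choose eventually golden numbers $\alpha_n\to\alpha$ and polynomials $P_n\in\mathcal P(\alpha_n)$ with $P_n\to P$. Let $\Delta_n$ be their Siegel disks. Pass to a subsequence so that $\overline{\Delta_n}\to H$ in the Hausdorff metric. Then $H$ is a continuum, $P(H)=H$, and $H$ contains $0$ and a critical point. By Lemma 3.1 and Proposition 3.2, $|P(z)|\ge\kappa|z|^2$ on $H$. ∎

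## 4. An angle function on $H$

From now on $P$ is basic uniCremer, and $P_n,\Delta_n,H$ are as above. In particular $H\subset J$.

The set $P_n^{-1}(\Delta_n)$ has between $1$ and $d-1$ components other than $\Delta_n$. Along a subsequence, their closures converge to continua $Y_1,\dots,Y_r$. Put $H^*=\bigcup Y_i$. Then
$$P(Y_i)=H,\quad P^{-1}(H)=H\cup H^*,\quad H\cap H^*\ne\emptyset,\quad 0\notin H^*,\quad Y_i\not\subset H.\tag{1}$$

The first two statements follow by passing to the limit. The third holds because a critical point on $\partial\Delta_n$ also lies on the boundary of another component.

For the fourth, suppose that $z_n\to0$, $z_n\notin\Delta_n$ and $P_n(z_n)=P_n(w_n)$ with $w_n\in\Delta_n$. Then $w_n\to0$ by Theorem B, which contradicts injectivity of $P_n$ on a fixed neighbourhood of $0$. Finally, $Y_i$ contains a zero of $P$. This zero is not $0$, so it is not in $H$.

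### The external circle map

Let $\Omega=\mathbb C\setminus H$ and $\Omega_n=\mathbb C\setminus\overline{\Delta_n}$. Let $\varphi$ and $\varphi_n$ map these domains conformally onto $\{|\zeta|>1\}$, with positive derivative at $\infty$. By the kernel theorem, $\varphi_n\to\varphi$ locally uniformly. We use Beurling's estimate in the following form.

**(B)** A curve in $\Omega_n$ of diameter at most $\varepsilon<1$ that ends on $\partial\Omega_n$ is mapped by $\varphi_n$ to a curve of diameter $O(\sqrt\varepsilon)$ that ends on the unit circle. The constant is independent of $n$, and the same holds for $\Omega$ and $\varphi$.

In the coordinate $x=\arg\varphi_n$, the map $P_n|_{\partial\Delta_n}$ lifts to an increasing homeomorphism $g_n:\mathbb R\to\mathbb R$ with translation number $\alpha_n$.

Each $g_n$ is $d$-Lipschitz. To see this, let $\omega$ be the harmonic measure in $\Omega_n\cup\{\infty\}$ of an open arc $I\subset\partial\Delta_n$. The function $y\mapsto\sum_{P_n(z)=y}\omega(z)$ is bounded, nonnegative and harmonic there. It has lower limits at least $1$ on $P_n(I)$, and it equals $d\,\omega(\infty)$ at $\infty$. So $P_n(I)$ has harmonic measure at most $d\,\omega(\infty)$ at $\infty$.

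Along a subsequence, $g_n$ therefore converges uniformly to a continuous nondecreasing map $g$ with translation number $\alpha$. By Poincaré's theorem there is a continuous nondecreasing $h:\mathbb R\to\mathbb R$ with $h(x+1)=h(x)+1$ and $h\circ g=h+\alpha$. Define
$$\vartheta(z)=h(\arg\varphi(z))\in\mathbb T\qquad(z\in\Omega).$$
For $a\in H$ define a continuous *real-valued* function on $\Omega$ by
$$\Theta_a(z)=\arg\frac{\varphi(z)}{z-a}+(h-\mathrm{id})(\arg\varphi(z)).$$
Here the first term is the branch vanishing at $\infty$, and $h-\mathrm{id}$ is $1$-periodic. Modulo $1$, $\Theta_a(z)$ equals $\vartheta(z)-\arg(z-a)$.

**Lemma 4.1.**

*(a) If $z_*\in H\setminus H^*$, then $\vartheta(Pz)-\vartheta(z)\to\alpha$ as $z\to z_*$ in $\Omega$.*

*(b) If $a\in H\setminus\{0\}$, then $\Theta_{Pa}(Pz)-\Theta_a(z)$ has a finite limit as $z\to0$ in $\Omega$.*

*Proof.* (a) Let $z\in\Omega$ with $|z-z_*|<\varepsilon$, where $\varepsilon$ is small. Then $Pz\in\Omega$ by (1). Let $w_n$ be a point of $\overline{\Delta_n}$ nearest to $z$. For large $n$, the segment $[z,w_n)$ has length less than $2\varepsilon$ and misses $P_n^{-1}(\overline{\Delta_n})$. So (B) applies to this segment and to its image under $P_n$. With $x_n=\arg\varphi_n(w_n)$, we obtain
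$$\arg\varphi_n(z)=x_n+O(\sqrt\varepsilon),\qquad\arg\varphi_n(P_nz)=g_n(x_n)+O(\sqrt\varepsilon).$$
Now $h\circ g_n-h\to\alpha$ uniformly. Let $n\to\infty$ and then $\varepsilon\to0$.

(b) Choose $a_n\in\Delta_n$ with $a_n\to a$. For $b\in\Delta_n$, define $\Theta^n_b$ on $\overline{\Omega_n}$ by the formula for $\Theta_b$, with $\varphi_n$ in place of $\varphi$. Put
$$D_n(z)=\Theta^n_{P_na_n}(P_nz)-\Theta^n_{a_n}(z).$$
For $z\in\Omega$ near $0$, $D_n(z)$ converges to the difference in (b).

Take $z_*=0$ in the proof of (a). Since $a$ and $Pa$ are nonzero, (B) shows that $|D_n(z)-D_n(w_n)|$ is bounded, for large $n$, by a quantity depending only on $\varepsilon$ and tending to $0$ with it. By Cauchy's criterion it now suffices to prove
$$\limsup_{n\to\infty}\ \operatorname{osc}\big(D_n,\ \partial\Delta_n\cap B(0,3\varepsilon)\big)=O(\varepsilon).\tag{2}$$

The polynomial $G_n(z,b)=(P_nz-P_nb)/(z-b)$ has no zero on the contractible set $\overline{\Delta_n}\times\Delta_n$. Let $L_n$ be a continuous argument of $G_n$ there. For $z\in\partial\Delta_n$ and $x=\arg\varphi_n(z)$,
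$$D_n(z)=h(g_nx)-h(x)-L_n(z,a_n)+k_n.\tag{3}$$
Here $k_n$ is an integer, independent of $z$ because $\partial\Delta_n$ is connected.

Let $G=\lim G_n$. By Theorem B, $G(z,0)=G(0,z)=P(z)/z$ has no zero on $H$. Choose a Jordan domain $U\supset H$ and a disk $B\subset U$ about $0$ such that $G$ has no zero on the closure of
$$W=(U\times B)\cup(B\times U).$$
The set $W$ is simply connected. For large $n$, let $L_n^*$ be the continuous argument of $G_n$ on $W$ that agrees with $L_n$ at $(0,0)$. Its gradient is bounded uniformly in $n$.

For $z\in\overline{\Delta_n}\cap B$, continue both arguments from $(0,0)$ to $(z,0)$ inside $\overline{\Delta_n}\times\{0\}$, and then to $(z,a_n)$ inside $\{z\}\times\Delta_n$. This gives $L_n(z,a_n)=L_n^*(z,a_n)$. Together with (3), this proves (2). ∎

Let $H^\circ$ be the set of $a\in H\setminus\{0\}$ for which $\liminf_{z\to0}\Theta_a(z)$ is finite. For such $a$ put
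$$s(a)=\liminf_{z\to0}\Theta_a(z)+\arg(-a)\in\mathbb T.$$

**Lemma 4.2.**

*(a) For $a\in H\setminus\{0\}$, we have $a\in H^\circ$ if and only if $Pa\in H^\circ$. In that case $s(Pa)=s(a)+\alpha$.*

*(b) If a continuum $M\subset J\setminus\{0\}$ meets $H^\circ$, then $M\cap H\subset H^\circ$ and $s$ is constant on $M\cap H$.*

*Proof.* (a) Near $0$, the map $P$ is a homeomorphism, and $z\in\Omega$ if and only if $Pz\in\Omega$. By Lemma 4.1(a), the limit in Lemma 4.1(b) equals $\alpha-\arg(-Pa)+\arg(-a)$ modulo $1$. The claim follows.

(b) The set $M\cap H$ is a full continuum avoiding $0$. For $a,a'$ in it, $\Theta_a-\Theta_{a'}$ is a branch of $\arg\frac{z-a'}{z-a}$. This branch extends continuously to the complement of $M\cap H$. Its value at $0$ is $\arg(-a')-\arg(-a)$ modulo $1$. ∎

**Lemma 4.3.** *Let $M\subset J\setminus\{0\}$ be a continuum and let $a\in M\cap H$. Let $\gamma\subset\mathbb C\setminus(H\cup M)$ be a simple curve from $\infty$ that lands at a point of $M$. Let $\tilde\vartheta$ be a continuous real lift of $\vartheta$ on the simply connected domain $D=\mathbb C\setminus(H\cup M\cup\gamma)$.*

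*Then $a\in H^\circ$, and $\tilde s=\liminf_{z\to0}\tilde\vartheta(z)$ is a lift of $s(a)$. All cluster values of $\tilde\vartheta$ at points of $H\setminus M$ lie in $[\tilde s,\tilde s+1]$.*

*Proof.* Write $\tilde\vartheta=h\circ\xi$, where $\xi$ is a branch of $\arg\varphi$ on $D$. Let $z,z'\in D$ tend to two points of $H\setminus M$, possibly equal. Join $z$ to $z'$ in $D$, and join each of them to a nearest point of $H$ by a segment. This gives a curve in $D$ with both ends on $H$.

Its image under $(\xi,\log|\varphi|)$ is a curve in the upper half-plane with endpoints $x,x'\in\mathbb R$. Since $\varphi$ is injective, this curve is disjoint from its translate by $1$. Hence $|x-x'|\le1$, and (B) gives
$$|\tilde\vartheta(z)-\tilde\vartheta(z')|\le1+o(1).$$
So the cluster values in question are finite, and any two differ by at most $1$.

By Lemma 4.1(a), the cluster set of $\vartheta$ at $0$ is invariant under rotation by $\alpha$. It is closed and nonempty, so it equals $\mathbb T$. Therefore both $\tilde s$ and $\tilde s+1$ are cluster values of $\tilde\vartheta$ at $0$. This proves the last assertion.

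Finally, $\tilde\vartheta-\Theta_a$ is a branch of $\arg(z-a)$ on $D$. It extends to the simply connected domain $\mathbb C\setminus(M\cup\gamma)$, which contains $0$. Thus $a\in H^\circ$ and $\tilde s\equiv s(a)$ modulo $1$. ∎

Such a curve $\gamma$ exists whenever $M\not\subset H$: follow an external ray to a point very near a point of $M\setminus H$, and then follow a segment to $M$. By (1), each $Y_i\cap H$ therefore lies in $H^\circ$. By Lemma 4.2, an orbit in $H$ visits each $Y_i$ at most once. Hence
$$\text{every orbit in }H\text{ visits }H^*\text{ at most }d-1\text{ times.}\tag{4}$$

## 5. Connecting $H$ to external rays

The following estimate replaces any control of the free critical orbits.

**Lemma 5.1.** *Let $U'\Subset U$ be bounded Jordan domains. Let $N$ be the number of pairs $(c,j)$ such that $c$ is a critical point of $P$, counted with multiplicity, $1\le j\le n$, and $P^j(c)\in U$. Then*
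$$\sum_V\deg(P^n|_V)\,(\operatorname{diam}V)^2\le C\,4^N.$$
*The sum is over the components $V$ of $P^{-n}(U')$, and $C$ does not depend on $n$.*

*Proof.* Each component $W$ of $P^{-n}(U)$ is simply connected. A proper map between disks with $k$ critical points has degree $k+1\le2^k$. Hence $\deg(P^n|_W)\le2^N$.

Let $\chi:U\to\mathbb D$ be conformal, with $|\chi|<r_0<1$ on $U'$. Put $F=\chi\circ P^n$ on $W$. For $V\subset W$ and $r_0<r<1$, the diameter of $V$ is at most the length of $\{|F|=r\}$. By the Cauchy–Schwarz inequality,
$$(\operatorname{diam}V)^2\le2\pi\,2^N\int_{|F|=r}\frac{|dz|}{|F'|}.$$
Integration in $r$ gives $(1-r_0)(\operatorname{diam}V)^2\le2\pi\,2^N\operatorname{area}(W)$.

The degrees of the components $V\subset W$ add up to at most $2^N$. The sets $W$ are disjoint and lie in a disk independent of $n$. Summing proves the lemma. ∎

**Proposition 5.2.** *There is a continuum $M\subset J\setminus\{0\}$ that meets $H^\circ$ and contains the landing point of an external ray.*

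*Proof.* **Step 1: the initial continuum.** Put $Q=P^2$. Choose $Y=Y_i$ and $a\in Y\cap H\subset H^\circ$. Choose $P$-preimages $a'\in H$ and $a''\in Y$ of $a$. Since $s(a')=s(a)-\alpha$, we have $a'\notin Y$, so $a'\ne a''$.

Let $Y'$ be the component of $P^{-1}(Y)$ containing $a''$, and put $Z=Y\cup Y'$. Choose $y_0\in Y$ with $Py_0=a'$ and $y_1\in Y'$ with $Py_1=a''$. Then $Z\subset J\setminus\{0\}$ is a continuum containing $a$ and two distinct $Q$-preimages $y_0,y_1$ of $a$.

We have $Q(Z)\subset H$, and $s$ is constant on $Z\cap H$. So every $P$-orbit visits $Z$ at most three times. By compactness there are Jordan domains $Z\subset U'\Subset U$ such that every orbit segment of length $100d$ visits $U$ at most three times. For the iterate $P^{2n}$, the number $N$ in Lemma 5.1 is then at most $n/10+3d$.

**Step 2: a binary tree of continua.** Put $y_\emptyset=a$. We construct points $y_w$ for all finite binary words $w$, and write $Z_w$ for the component of $Q^{-|w|}(Z)$ containing $y_w$. For all letters $b,e$ we require:

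1. $Q(y_{bw})=y_w$;
2. $y_{0w}\ne y_{1w}$, unless this point is critical for $Q$;
3. $y_{we}\in Z_w$.

These conditions hold for $w=\emptyset$. Suppose they hold for $w$. Both $Z_{0w}$ and $Z_{1w}$ map onto $Z_w$. If they are different, choose a preimage $y_{bwe}\in Z_{bw}$ of $y_{we}$ in each. If they coincide, the degree of $Q$ on this continuum is at least two, by condition 2. We then choose two preimages of $y_{we}$ in it, counted with multiplicity. This completes the induction on length.

By conditions 1 and 2, each $z\in Q^{-n}(a)$ equals $y_w$ for at most $\deg_zQ^n$ words of length $n$. Lemma 5.1 therefore gives
$$\sum_{|w|=n}(\operatorname{diam}Z_w)^2\le C\,4^{n/10}.$$
Let $\mathbb P$ be the fair coin measure on infinite binary words $w$, and let $w|n$ be the prefix of length $n$. The expectation of $\operatorname{diam}Z_{w|n}$ is $O(2^{-2n/5})$. So almost surely $\sum_n\operatorname{diam}Z_{w|n}<\infty$. In that case $\tau(w)=\lim y_{w|n}$ exists, and
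$$M_w=\{\tau(w)\}\cup\bigcup_{n\ge0}Z_{w|n}$$
is a continuum containing $a$. No $Z_{w|n}$ contains $0$, because $0$ is fixed and $0\notin Z$.

**Step 3: typical tips are landing points.** We have $Q(\tau(bw))=\tau(w)$ almost surely. Thus $\mu=\tau_*\mathbb P$ is an ergodic $Q$-invariant measure on $J$. An atom of $\mu$ must be periodic, so $\mu$ gives no mass to the critical points of $Q$.

Suppose $\tau(0w)=\tau(1w)$ is not critical. By local injectivity, $y_{0(w|n)}=y_{1(w|n)}$ is a noncritical point for large $n$, contrary to condition 2. Hence $\tau(0w)\ne\tau(1w)$ almost surely. Consequently, if $Q$ is injective on a Borel set $E$, then
$$\mu(E)=\tfrac12\int\big(1_E(\tau(0w))+1_E(\tau(1w))\big)\,d\mathbb P(w)\le\tfrac12\,\mu(Q(E)).$$

Partition $J$ into finitely many Borel sets on which $Q$ is injective. Every element of the $n$-th dynamical refinement has measure at most $2^{-n}$. So $\mu$ has no atoms and has entropy at least $\log2$. By (Q4), for almost every $w$ the point $\tau(w)$ is a nonzero landing point. Take $M=M_w$. ∎

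Choose $a_0\in M\cap H^\circ$ and points $a_k\in H$ with $P(a_{k+1})=a_k$. Let $M_k$ be the component of $P^{-k}(M)$ containing $a_k$. It avoids $0$ and maps onto $M$, so some ray $R_{t_k}$ lands in it. By Lemma 4.2(a),
$$s(a_k)=s(a_0)-k\alpha.$$
The continua $M_k$ are pairwise disjoint. Otherwise Lemma 4.2(b), applied to $M_j\cup M_k$, would give $s(a_j)=s(a_k)$ for some $j\ne k$.

## 6. The rotation factor

**Proposition 6.1.** *There is a continuous monotone degree one map $\pi:\mathbb T\to\mathbb T$ such that:*

*(a) $\pi(\sigma t)=\pi(t)+\alpha$ whenever $\operatorname{Imp}(t)$ meets $H\setminus H^*$;*

*(b) $\pi$ is constant on $A(z)$ for every $z\in J\setminus H$.*

*Proof.* Let $z(t,\rho)$ be the point of external angle $t\in\mathbb R$ and potential $\rho>0$. Lift $\vartheta(z(t,\rho))$ to a continuous real function $\hat\vartheta(t,\rho)$. Then $\hat\vartheta(t+1,\rho)=\hat\vartheta(t,\rho)+1$. Define
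$$\hat\pi(t)=\lim_{\varepsilon\to0}\ \inf\{\hat\vartheta(t',\rho): t'>t,\ |z(t',\rho)|<\varepsilon\}.$$
This function is nondecreasing, and $\hat\pi(t+1)=\hat\pi(t)+1$.

Let $t$ be a lift of $t_k$, and apply Lemma 4.3 to $M_k$ and $\gamma=R_{t_k}$. The strip $t<t'<t+1$ parametrizes a dense connected subset of $D$. It follows that $\hat\pi(t)$ is finite and is a lift of $s(a_k)$. Thus $\hat\pi$ is finite everywhere and has dense image, so it is continuous. Let $\pi$ be the induced circle map.

(a) Suppose that $z(u_i,\rho_i)\to z_*\in H$ and $u_i\to u$. The point $z_*$ lies in at most one $M_k$. Let $t$ be a lift of $t_k$ for any other $k$. Lemma 4.3 gives
$$\liminf_i\hat\vartheta(u_i,\rho_i)\ge\hat\pi(t)\ \text{ if }t<u,\qquad\limsup_i\hat\vartheta(u_i,\rho_i)\le\hat\pi(t)\ \text{ if }t>u.$$
These values $\hat\pi(t)$ are dense in $\mathbb R$. Hence $\hat\vartheta(u_i,\rho_i)\to\hat\pi(u)$. Apply this to the sequence and to its image under $P$, and use Lemma 4.1(a).

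(b) Suppose that $t,t'\in A(z)$ and $\pi(t)\ne\pi(t')$. The values $\pi(t_k)$ are dense. So we can choose $t_j,t_k$ separating $t$ from $t'$, with $z\notin M_j\cup M_k$. The set
$$\Gamma=R_{t_j}\cup M_j\cup H\cup M_k\cup R_{t_k}$$
is closed and connected, and it misses a disk about $z$. That disk meets rays with angles arbitrarily near $t$ and $t'$. Two such rays, joined inside the disk, give a simple curve from $\infty$ to $\infty$ that misses $\Gamma$ and separates $R_{t_j}$ from $R_{t_k}$. This contradicts the connectedness of $\Gamma$. ∎

Define
$$X=\{t:\pi(\sigma^nt)=\pi(t)+n\alpha\text{ for all }n\ge0\},\qquad X^*=\bigcup_{n\ge0}\sigma^{-n}(X).$$
The set $X$ is closed and forward invariant, and $X^*$ contains no periodic angle.

Any invariant probability measure on $X$ projects under $\pi$ to Lebesgue measure. Since $\pi$ is injective outside countably many fibres, it is a measurable isomorphism with the rotation. Hence $X$ has zero entropy, and $X^*$ has packing dimension zero.

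By Proposition 6.1(a) and (4),
$$A(0)\subset X,\qquad\text{and}\qquad A(z)\subset X^*\text{ whenever the orbit of }z\text{ meets }H.\tag{5}$$
This proves **part (4)** of Theorem A. It also shows that the impression of a periodic angle does not contain $0$. By [BO, Theorem 5.10], this proves **part (1)**.

**Lemma 6.2.** *Let $\emptyset\ne\Sigma\subset A(z)$, let $q\ge1$, and let $y\in\operatorname{Imp}(\Sigma)\cap\operatorname{Imp}(\sigma^q\Sigma)$. Suppose that the orbits of $z$ and $y$ avoid $H$. Then $\Sigma$ consists of one periodic angle, whose impression is $\{z\}$.*

*Proof.* By Proposition 6.1(b) at $P^{kq}z$, the map $\pi$ is constant on each $\sigma^{kq}\Sigma$. By the same statement at $P^{kq}y$, consecutive constants agree. So $\pi$ is constant on the closed set
$$\Sigma'=\overline{\bigcup_{k\ge0}\sigma^{kq}\Sigma}.$$
Since $\sigma^q\Sigma'\subset\Sigma'$ and $q\alpha\notin\mathbb Z$, the set $\Sigma'$ misses $X$. By (5), the compact set $L=\operatorname{Imp}(\Sigma')$ avoids $0$.

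The set $L$ is connected. Indeed, each $\operatorname{Imp}(\sigma^{kq}\Sigma)$ is connected, consecutive ones meet, and every impression of an angle in $\Sigma'$ meets the closure of their union.

Also $P^q(L)\subset L$, so $L=\{z\}$ by (Q3b). Thus $z$ is a repelling periodic point at which all rays of $\Sigma'$ land. Only one ray lands at such a point, so $\Sigma'$ is a single periodic angle. ∎

Let $t$ have period $q$. Its ray lands at a point $z$ with $P^qz=z$. Since $t\notin X^*$, the orbit of $z$ avoids $H$. Lemma 6.2, with $\Sigma=A(z)$ and $y=z$, shows that $t$ is regular. This proves **part (2)**.

**Corollary 6.3.** *If $\nu$ is an ergodic $\sigma$-invariant probability measure with positive entropy, then $\nu(A(z))=0$ for every $z\in J$.*

*Proof.* The measure $\nu$ has no atoms, and $\nu(X^*)=0$. Suppose that $\nu(A(z))>0$. By (5), the orbit of $z$ avoids $H$. By Poincaré recurrence, $A(z)$ meets $\sigma^qA(z)$ for some $q\ge1$. Lemma 6.2, with $\Sigma=A(z)$ and $y=z$, shows that $A(z)$ is a single angle. This is a contradiction. ∎

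## 7. Proof of part (3)

### Large impressions

Fix $\delta>0$. Let $N_n$ be the number of words that occur as the first $n$ base-$d$ digits of angles in $E_\delta$. We must show that $\frac1n\log^+N_n\to0$.

Take a subsequence along which this quantity tends to its upper limit, and along which the measures
$$m_n=\frac1n\sum_{c}\sum_{j=1}^n\delta_{P^j(c)}$$
converge weakly to a finite measure $m$. Here $c$ runs over the critical points, with multiplicity. Fix $\eta>0$ and put
$$B=\{t:m(\operatorname{Imp}(t))\ge\eta\}.$$
This set is closed, by upper semicontinuity of impressions.

**Orbit segments near $B$.** For every ergodic $\nu$ with positive entropy, Fubini's theorem and Corollary 6.3 give
$$\int m(\operatorname{Imp}(t))\,d\nu(t)=\int\nu(A(z))\,dm(z)=0.$$
So $\nu(B)=0$. By the variational principle, $B_\infty=\bigcap_{k\ge0}\sigma^{-k}B$ is empty or has zero entropy.

Choose $\ell\ge1$ and an open set $O_1\supset B_\infty$ whose angles have at most $e^{\eta\ell}$ initial words of length $\ell$. By compactness there are $r\ge\ell$ and an open set $O\supset B$ with $\bigcap_{k<r}\sigma^{-k}O\subset O_1$. Splitting words into blocks of length $\ell$, we obtain:

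**(I)** The angles $t$ with $\sigma^kt\in O$ for all $0\le k<i$ have at most $Ce^{\eta i}$ initial words of length $i$.

Here and below, constants may depend on $\eta$, but not on $i$, $j$ or $n$.

**Visits away from $B$.** Let $t\notin O$. Its impression is a full continuum of $m$-measure less than $\eta$. Choose Jordan domains
$$\operatorname{Imp}(t)\subset U'\Subset U\qquad\text{with}\qquad m(\overline U)<\eta.$$
Next choose a short open arc $I\ni t$ and $\rho_0>0$ such that the box $\{z(u,\rho):u\in I,\ 0<\rho<\rho_0\}$ has closure in $U'$. Finitely many such arcs cover $\mathbb T\setminus O$. For all large $n$ in our subsequence, $m_n(U)<\eta$ for each of the corresponding domains $U$.

Fix one of these arcs $I$, and let $j\le n$. The box has $d^j$ lifts under $P^j$, one for each component of $\sigma^{-j}I$. The closure of each lift lies in a single component $V$ of $P^{-j}(U')$, and $V$ contains at most $\deg(P^j|_V)$ lifts.

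If a component of $\sigma^{-j}I$ meets $E_\delta$, the corresponding $V$ has diameter at least $\delta$. By Lemma 5.1, at most $C4^{\eta n}\delta^{-2}$ components of $\sigma^{-j}I$ meet $E_\delta$. Each has length less than $d^{-j}$, so it accounts for at most two words of length $j$. Therefore:

**(II)** For $j\le n$, the angles $t\in E_\delta$ with $\sigma^jt\notin O$ have at most $C4^{\eta n}\delta^{-2}$ initial words of length $j$.

**The count.** Classify $t\in E_\delta$ by the last $j<n$ with $\sigma^jt\notin O$. Apply (II) to the first $j$ digits, allow $d$ choices for the next digit, and apply (I) to the remaining ones. If there is no such $j$, use (I) alone. We get
$$N_n\le C(n+1)(4e)^{\eta n}(1+\delta^{-2})$$
for all large $n$ in the subsequence.

Since $\eta$ was arbitrary, $E_\delta$ has upper box dimension zero. Hence the set $E=\bigcup_kE_{1/k}$ of angles with nondegenerate impression has packing dimension zero.

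### Shared impressions

It remains to show that only countably many non-regular angles lie outside $E\cup X^*$. Let $t$ be such an angle. We may assume that it is not eventually periodic. Then $\operatorname{Imp}(t)=\{z\}$, and $\Sigma=A(z)$ contains at least two angles.

By (5), the orbit of $z$ avoids $H$. By Proposition 6.1(b), $\pi(\sigma^nt')=\pi(\sigma^nt)$ for all $t'\in\Sigma$ and all $n$. So $\Sigma$ misses $X^*$, and all forward images of the continuum $\operatorname{Imp}(\Sigma)$ avoid $H$.

These images are pairwise disjoint. Otherwise Lemma 6.2, applied to some $\sigma^n\Sigma$, would make $t$ eventually periodic. By (Q3c), $\sigma^n\Sigma=\{\sigma^nt\}$ for some $n$.

Thus $\Sigma$ is finite, and $P^n$ maps $\operatorname{Imp}(\Sigma)$ to a point. So all rays of $\Sigma$ land at $z$. They have the same image under $P^n$, so $z$ is a critical point of $P^n$. There are countably many such points $z$, and each contributes finitely many angles. This completes the proof of Theorem A. ∎
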